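\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}
\newtheorem{lma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[A second closed characteristic in $\R^6$]{A second closed characteristic in $\R^6$ outside resonances of order at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every compact star-shaped hypersurface in $\R^{2n}$ is expected to carry at least $n$ closed characteristics. For $n\geq 3$, in the absence of convexity or non-degeneracy, even the existence of a second one is an open problem. We show that in $\R^6$ a second closed characteristic exists unless the first is elliptic, has Conley--Zehnder index zero, and has multipliers which are roots of unity in a resonance of order at most three. These resonant cases remain open. The proof combines Smith theory for the rotation of loops, a Morse inequality for the $p$-torsion that it produces, and a concatenation product.
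\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Let $\Sigma\subset\R^{2n}$ be a smooth compact star-shaped hypersurface, transverse to the radial vector field. Its closed characteristics are the simple closed orbits of a Reeb flow on the standard contact sphere, and every such flow arises in this way. Rabinowitz \cite{Ra} proved that there is at least one. An irrational ellipsoid has exactly $n$, and the multiplicity conjecture asserts that there are never fewer.

Much is known under convexity assumptions. Long and Zhu \cite{LZ} found $\lfloor n/2\rfloor+1$ closed characteristics on convex hypersurfaces, and Wang, Hu and Long \cite{WHL} found three in $\R^6$. \c{C}ineli, Ginzburg and G\"urel \cite{CGG1} proved the conjecture for all dynamically convex hypersurfaces; see also \cite{CGG2}. Without convexity, two closed characteristics exist if all closed orbits are non-degenerate \cite{Gu,AGKM}, and $n$ exist under further index assumptions \cite{DLLW,FZ}.

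With no assumption at all, a second closed characteristic is known only in $\R^4$, by work of Cristofaro-Gardiner and Hutchings \cite{CH}, Ginzburg, Hein, Hryniewicz and Macarini \cite{GHHM}, and Liu and Long \cite{LL}. In higher dimensions the degenerate iterates of a single orbit can have a large amount of local homology. This is enough to satisfy the Morse inequalities and the resonance identities of \cite{Vi,LLW}.

In this paper we treat $\R^6$, allowing arbitrary degeneracy and arbitrary indices. We do not solve the two-orbit problem there completely. We prove that a second orbit exists except possibly when the first is elliptic of index zero and lies in one of three resonances of order at most three.

The proof rests on three constraints. The first comes from the Smith inequality, which entered Floer theory through \cite{Se,SZ,Sh}. A rank that is bounded and cannot decrease under $p$-fold iteration must eventually be constant. This argument was used by Atallah and Shelukhin \cite{AS} for Hamiltonian diffeomorphisms of finite order, and by \c{C}ineli, Ginzburg and G\"urel \cite{CGG1} for Reeb flows.

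The second constraint uses localization with coefficients in $\Z_{(p)}$. It turns the rotation operator at a given action into $p$-torsion at $p$ times that action, and the torsion is then bounded as in Pitcher's form of the Morse inequalities \cite{Pi}.

The third comes from a product. Products of local classes with extremal index growth appear in the work of Goresky and Hingston \cite{GH} on closed geodesics and of \c{C}ineli, Ginzburg and G\"urel \cite{CGG3} on pseudo-rotations. Our product is a join of sublevel sets, as in the generating function theory of Givental \cite{Gi} and Allais \cite{Al}. All of our arguments take place in finite dimensions.

\subsection{Main results}

\subsubsection{Two closed characteristics}

The multipliers of a closed characteristic are the eigenvalues of its linearized Poincar\'e map. We normalize the Conley--Zehnder index so that the shortest orbit on an irrational ellipsoid in $\R^6$ has index $4$.

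\begin{thm}\label{thm: main}
Let $\Sigma\subset\R^6$ be a smooth compact star-shaped hypersurface which carries only one closed characteristic $x$. Then $x$ is non-degenerate of Conley--Zehnder index $0$, and its multipliers $\lambda_1^{\pm1},\lambda_2^{\pm1}$ are roots of unity. Moreover, they can be labelled so that
\[
\lambda_1=-1,\qquad\text{or}\qquad \lambda_1^3=1,\qquad\text{or}\qquad \lambda_1\lambda_2^2=1 .
\]
\end{thm}

An elliptic orbit is said to have a \emph{resonance of order at most three} if $\lambda_1^{a}\lambda_2^{b}=1$ for some integers with $0<|a|+|b|\leq 3$.

\begin{cor}
A Reeb flow on the standard contact $S^5$ has at least two simple closed orbits, provided that it has no simple non-degenerate elliptic orbit of index zero with a resonance of order at most three.
\end{cor}

\subsubsection{Three constraints on a single orbit}

From now on we assume that $\Sigma\subset\R^6$ carries only one closed characteristic $x$. We state the three steps of the proof here, and give the precise definitions in Section \ref{sec: prelim}.

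Let $e_{k,d}$ be the rank of the $S^1$-equivariant local homology of the iterate $x^k$ in degree $d$, and let $c_d=\sum_{k\geq1}e_{k,d}$ be the Morse numbers. The first step shows that they are eventually constant in each parity.

\begin{thm}\label{thm: covering}
There are integers $D_1\geq0$ and $D_0=D_1+1$ such that $c_d=D_0$ for all even $d\geq4$ and $c_d=D_1$ for all odd $d\geq3$.
\end{thm}

Let $b_d$ be the number of finite bars of degree $d$ in the rational $S^1$-equivariant homology, filtered by action. Let $V_t$ be the non-equivariant homology at action $t$, and let $\Delta$ be the operator on it given by rotating loops. The second step bounds $\Delta$ in terms of the number of bars.

\begin{thm}\label{thm: torsion}
For every regular value $t>0$, the rank over $\Q$ of $\Delta\colon V_{t,2}\to V_{t,3}$ is at most $b_3$.
\end{thm}

Apart from one case, which is handled by a known result, Theorem \ref{thm: covering} gives $b_1=b_3+1$. Theorem \ref{thm: torsion} then shows that the bars of degree one cannot all be born at the same action. From this we deduce that $x$ is non-degenerate and elliptic. The third step deals with such orbits. We write $\{\cdot\}$ for the fractional part and $\mu(l)$ for the index of $x^l$.

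\begin{thm}\label{thm: product}
Suppose that the multipliers of $x$ are $e^{\pm2\pi i\theta_1},e^{\pm2\pi i\theta_2}$, where $\theta_1,\theta_2$ are the rotation numbers of Section \ref{subsec: setup}. Let $x^l$ be non-degenerate, and suppose either that $\mu(l)=0$, or that $l=1$ and $\mu(1)\neq4$. Then there is no integer $k$ with
\[
0<\{k\theta_j\}<1-\{l\theta_j\}\qquad\text{for }j=1,2 .
\]
\end{thm}

Theorem \ref{thm: main} follows by an elementary study of the subgroup of $(\R/\Z)^2$ generated by $(\theta_1,\theta_2)$. In the three resonant cases this study gives no contradiction.

\section{Preliminary material}\label{sec: prelim}

\subsection{Basic setup}\label{subsec: setup}

We identify $\R^6$ with $\C^3$ and write $\ip{\cdot,\cdot}$ for real inner products. Let $H$ be the positively $2$-homogeneous function with $\Sigma=H^{-1}(1)$. It is smooth away from the origin, and $\nabla H$ is Lipschitz with some constant $L\geq1$. Closed characteristics are the periodic orbits of $\dot z=i\nabla H(z)$ on $\Sigma$. After rescaling $\Sigma$, we assume that $x$ has minimal period $1$.

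Let $P\in Sp(4,\R)$ be the linearized Poincar\'e map of $x$. Put $\nu(k)=\dim\ker(P^k-1)$, and let $\mu(k)$ be the lower semicontinuous Conley--Zehnder index of $x^k$. The multipliers form two pairs $\lambda_j^{\pm1}$. A pair is \emph{elliptic} if it lies on the unit circle, and \emph{hyperbolic} otherwise.

The iteration formula of Bott and Long \cite[Chapters 8 and 9]{Lo} provides \emph{rotation numbers} $\theta_1,\theta_2\in\R$ with the following properties. An elliptic pair is $e^{\pm2\pi i\theta_j}$. For a hyperbolic pair, $2\theta_j$ is an integer, which is odd exactly when the pair is real and negative. The mean index of $x$ is $2\delta$, where $\delta=\theta_1+\theta_2$. Put
\[
\mu_0(k)=\sum_{j=1}^2\big(\lfloor k\theta_j\rfloor+\lceil k\theta_j\rceil\big).
\]
For each root of unity $\lambda$, taken up to inversion and occurring in $g_\lambda$ of the pairs, there are integers $-g_\lambda\leq s^-_\lambda\leq s^+_\lambda\leq g_\lambda$ such that
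\begin{equation}\label{eq: Bott}
\mu(k)=\mu_0(k)+\sum_{\lambda^k=1}s_\lambda^-,\qquad \mu(k)+\nu(k)=\mu_0(k)+\sum_{\lambda^k=1}s_\lambda^+ .
\end{equation}
We write $g(k)=\sum_{\lambda^k=1}g_\lambda\in\{0,1,2\}$.

We use two known results at this point. First, the resonance identity \cite{LLW} for a single closed characteristic says that its mean index is positive and equals twice a rational number, its mean Euler characteristic. Thus $\delta\in\Q_{>0}$. Second, if all closed orbits on a star-shaped hypersurface are non-degenerate, then there are at least two simple ones \cite{AGKM}.

If one $\theta_j$ were irrational, both would be, and all $x^k$ would be non-degenerate. Hence $\theta_1,\theta_2\in\Q$. Let $m$ be their least common denominator, and let $N=m\delta\in\Z_{>0}$.

\subsection{Finite-dimensional reduction}

On loops $z\colon\R/\Z\to\C^3$ consider the functional
\[
\cA_t(z)=\int_0^1\Big(\tfrac12\ip{-i\dot z,z}-tH(z)\Big)\,ds,\qquad t>0 .
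\]
For real $M>0$, let $Z=Z_M$ be the span of the Fourier modes $e^{2\pi ijs}v$ with $|j|<M$. Let $\Pi$ be the projection to $Z$, and let $Z^\pm$ be the closed span of the modes with $\pm j\geq M$.

We always assume that $M\geq Lt$, and we refer to a choice of $M$ as a \emph{model}. Then $\cA_t$ is strictly convex along $Z^+$ and strictly concave along $Z^-$. The saddle point reduction of Amann and Zehnder \cite{AZ,Ch} defines
\[
a_t(\xi)=\min_{z^+\in Z^+}\max_{z^-\in Z^-}\cA_t(\xi+z^++z^-),\qquad\xi\in Z .
\]
The saddle point is the unique loop $z=z_\xi$ with $\Pi z=\xi$ and $-i\dot z-t\nabla H(z)\in Z$. The function $a_t(\xi)$ is $C^1$ in $(t,\xi)$, positively $2$-homogeneous in $\xi$, and invariant under rotation of loops. It satisfies $\partial_ta_t(\xi)<0$ for $\xi\neq0$.

The non-zero critical points of $a_t$ correspond to the non-zero solutions of $\dot z=it\nabla H(z)$. Such solutions avoid the origin, so by the implicit function theorem $z_\xi$ and $a_t$ are smooth near these points.

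Let $B\subset Z$ be the unit ball, and put
\[
X_t=\{\xi\in\partial B:\ a_t(\xi)\leq0\},\qquad V_t=H_*(B,X_t).
\]
The sets $X_t$ are sublevel sets of the $C^1$ function $f$ defined by $a_{f(\xi)}(\xi)=0$. Its critical values are the integers $k\geq1$, which we call \emph{levels}. The critical set at level $k$ is a single circle $O_k$, with isotropy group $\Z/k$, corresponding to $x^k$. For non-integer $t$, the set $X_t$ is a compact $C^1$-manifold with boundary, equivariantly isotopic to a smooth one. We write $k\pm$ for $k\pm\frac12$.

Let $r=6\lceil M\rceil$ be the dimension of the span of the modes in $Z$ with $j\leq0$. \emph{We lower all homological degrees by the even number $r-4$.}

\begin{lma}\label{lma: stab}
With any coefficients, the graded groups $V_t$ and the maps $V_t\to V_{t'}$, for non-integer $t<t'$, do not depend on the model.
\end{lma}

\begin{proof}
The group $V_t$ is the Borel--Moore homology of the cone $\{a_t\leq0\}$. Let $M'>M$, and write $Z_{M'}=Z\oplus Y^+\oplus Y^-$. The function $a'_t$ of the larger model is strictly convex along $Y^+$ and strictly concave along $Y^-$, with saddle value $a_t$. Let $a''_t$ be its minimum over $Y^+$.

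The projection $\{a'_t\leq0\}\to\{a''_t\leq0\}$ is proper with convex fibres, so it induces an isomorphism on Borel--Moore homology. The projection $\{a''_t>0\}\to\{a_t>0\}$ has open convex fibres, so it is a homotopy equivalence. Alexander duality now identifies the two groups, with a shift by $\dim Y^-=r'-r$. All of these maps commute with the inclusions in $t$.
\end{proof}

\subsection{Local homology}

The Hessian of $a_k$ along $O_k$ has index $r-3$ plus the Maslov-type index of the linearized flow in $\C^3$ \cite[Chapter 6]{Lo}. That flow is the direct sum of the transverse linearized flow and the identity on the span of $x$ and $\dot x$. The identity contributes $-1$. Hence, on a slice transverse to $O_k$ in $\partial B$, the function $f$ has index $\mu(k)+r-4$ and nullity $\nu(k)$.

The equivariant splitting lemma \cite{GM} writes $f$ on the slice as
\[
k+f_k^0(y)+|y_+|^2-|y_-|^2,\qquad y\in\ker(P^k-1).
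\]
Here $f^0_k$ has an isolated critical point at $0$, and a generator of $\Z/k$ acts on $y$ by $P$. Enlarging $M$ adds only non-degenerate variables, so it does not change $f_k^0$.

For each integer $h\geq1$, the map $\xi(s)\mapsto\xi(hs)$ identifies $Z_M$ with the fixed space of $\Z/h$ in $Z_{hM}$. Uniqueness of the saddle point gives
\begin{equation}\label{eq: fixed}
a_{ht}\big(\xi(h\,\cdot)\big)=h\,a_t(\xi).
\end{equation}
This has two consequences.

First, if $k'$ divides $k$, then $f^0_{k'}$ is a positive multiple of the restriction of $f_k^0$ to $\ker(P^{k'}-1)$. So, up to a positive factor, $f_k^0$ depends only on the set of multipliers with $\lambda^k=1$. In particular there are only finitely many of these germs.

Second, the fixed part of the space of the $y_-$ has dimension $\mu(1)$ modulo $2$. So a generator of $\Z/k$ acts on the orientation of this space by $(-1)^{\mu(k)-\mu(1)}$.

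Let $C(k)$ be the local homology of $f$ on the slice. It is the local homology of $f_k^0$, shifted by $\mu(k)$ and twisted by this sign. We define
\[
e_{k,d}=\dim_\Q C_d(k)^{\Z/k},\qquad e_k(q)=\sum_de_{k,d}\,q^d .
\]
When $e_{k,d}\neq0$, we say that level $k$ has a \emph{generator} of degree $d$.

A prime $p$ is \emph{large} if it does not divide $2m$ or the order of any torsion element in the integral local homology of the germs $f_k^0$. The pair $(X_{k+},X_{k-})$ is, up to excision and homotopy, the mapping torus of a generator of $\Z/k$ acting on a local pair in the slice. Thus the following hold.
\begin{itemize}
\item Over $\Q$, and over $\F_p$ for large $p$, the group $L_k=H_*(X_{k+},X_{k-})$ has Poincar\'e polynomial $(1+q)e_k(q)$.
\item Over $\Q$, and over $\F_p$ or $\Z_{(p)}$ for large $p\nmid k$, the group $H_*^{S^1}(X_{k+},X_{k-})$ is free with Poincar\'e polynomial $e_k(q)$. The class $u\in H^2(BS^1)$ acts on it by zero.
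\end{itemize}
By \eqref{eq: Bott} and the two consequences above,
\begin{equation}\label{eq: periodic}
e_{k+m}(q)=q^{2N}e_k(q).
\end{equation}
We use this formula to define $e_k$ for all $k\in\Z$.

\begin{lma}\label{lma: local}
The generators have the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $g(k)=0$, then $e_k=q^{\mu_0(k)}$ when $\mu_0(k)\equiv\mu(1)\pmod 2$, and $e_k=0$ otherwise.
\item If $g(k)=1$, then $C(k)$ is concentrated in one degree $\mu_0(k)+\epsilon$. Here $\epsilon\in\{-1,0,1\}$ depends only on the pair with $\lambda^k=1$.
\item If $g(k)=2$ and $e_{k,d}\neq0$ for one of $d=2k\delta\pm2$, then $e_k=q^d$.
\item If $e_{k,d}\neq0$, then $|d-2k\delta|\leq2$, with equality only in the situation of (iii). If moreover $d$ is odd, then $|d-2k\delta|\leq1$.
\end{enumerate}
In particular, generators at levels $k\geq1$ have non-negative degree.
\end{lma}

\begin{proof}
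The local homology of an isolated critical point in $\R^\nu$ lies in degrees $0,\dots,\nu$. If it is non-zero in degree $0$ or $\nu$, then the point is a strict local extremum, and the local homology has total rank one. Together with \eqref{eq: Bott}, this gives (i)--(iii).

For (iv), each pair contributes at most $1$ to $|d-2k\delta|$. It contributes $0$ if it is hyperbolic, and less than $1$ if $\lambda_j^k\neq1$. If the total exceeds $1$ and $g(k)\leq1$, then both pairs are elliptic and each adds an odd number to $d$, so $d$ is even. If $g(k)=2$, then $2k\delta$ is even, and the claim is clear.
\end{proof}

\subsection{Filtered homology}

\begin{lma}\label{lma: support}
Take coefficients in $\Q$, or in $\F_p$ or $\Z_{(p)}$ for a large prime $p$. For $0<t<1$, the group $V_t$ is free of rank one and lies in degree $4$. For every non-integer $t$,
\[
V_{t,d}=0\qquad\text{unless}\qquad 2t\delta-2<d\leq2t\delta+4 .
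\]
Over a field, $V_t$ has Euler characteristic $1$, and $\dim V_t$ is bounded independently of $t$.
\end{lma}

\begin{proof}
For $H=c|z|^2$ we have $a_t(\xi)=\sum_j(\pi j-tc)|\xi_j|^2$. So for this Hamiltonian $V_t$ has rank one and lies in degree $4+6\lfloor tc/\pi\rfloor$.

The reduced function is monotone in $H$, and $c'|z|^2\leq H\leq c''|z|^2$ for some $c',c''>0$. Comparing the corresponding sets $X_t$ for small $t$ gives the first claim. For each $t$, the comparison also shows that $V_t\to V_{t'}$ vanishes for large $t'$, since it factors through a map between groups lying in different degrees.

Now use the exact sequences
\begin{equation}\label{eq: LES}
\cdots\to L_{k,d}\to V_{k-,d}\to V_{k+,d}\to L_{k,d-1}\to\cdots .
\end{equation}
The group $L_k$ has bounded rank and Euler characteristic zero, and it lies in the degrees from $2k\delta-2$ to $2k\delta+3$. Every class in $V_t$ is killed at some level $k>t$, which gives the lower bound on $d$. The upper bound follows from the levels $k<t$. Finally, only boundedly many levels contribute to the degrees in which $V_t$ can be non-zero.
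\end{proof}

Consider the persistence module
\[
E_t=H_*^{S^1}(X_t,X_{1/2};\Q).
\]
For a given range of degrees, take $t$ and $M$ large. By Lemma \ref{lma: support}, $E_t$ then agrees in that range with $H^{S^1}_*(B,X_{1/2};\Q)$. This has dimension $h_d=1$ for even $d\geq4$, and $h_d=0$ otherwise.

Let $b_d$ be the number of finite bars of degree $d$. Such a bar is born at a generator of degree $d$, and dies at a generator of degree $d+1$ at a higher level. Hence
\begin{equation}\label{eq: Morse}
c_d=h_d+b_d+b_{d-1}.
\end{equation}
In particular $b_d$ does not depend on the model, once $M$ is large enough.

For an $S^1$-pair, let $\Delta\colon H_d\to H_{d+1}$ be the sweep by the circle action. It is the composite $H_d\to H_d^{S^1}\to H_{d+1}$ of two maps in the Gysin sequence. Up to sign, it is also the differential $d^2$ in the Serre spectral sequence of the Borel fibration.

\section{Smith theory and the Morse numbers}

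\subsection{Localization}

Let $p$ be a prime, and suppose that $pt\notin\Z$. By \eqref{eq: fixed}, the $\Z/p$-fixed part of the pair $(B,X_{pt})$ in the model $pM$ is the pair $(B,X_t)$ in the model $M$, with the circle acting through its $p$-th power. Call this pair $Y_t$. The degree shifts in the two models differ by an even number.

\begin{lma}\label{lma: loc}
The inclusion $Y_t\subset(B,X_{pt})$ induces isomorphisms on $S^1$-equivariant homology and cohomology in all sufficiently high degrees, with coefficients in $\F_p$ or $\Z_{(p)}$. The mod $p$ Serre spectral sequence of the Borel fibration of $Y_t$ degenerates.
\end{lma}

\begin{proof}
Outside the fixed set of $\Z/p$, all isotropy groups are finite of order prime to $p$. So the relative equivariant groups are those of the orbit space, and they vanish in high degrees \cite{Br}.

The Borel fibration of $Y_t$ becomes trivial over $B\Z/p$, and the map $H^*(BS^1;\F_p)\to H^*(B\Z/p;\F_p)$ is injective. Hence all its differentials vanish.
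\end{proof}

\begin{prop}\label{prop: saturation}
Let $p$ be a large prime, and take coefficients in $\F_p$. There is an integer $k_0\geq0$ such that, for every level $k$ with $pk_0<k<pk_0+p$, the Poincar\'e polynomials $\pi_t(q)$ of $V_t$ satisfy
\begin{equation}\label{eq: step}
\pi_{k-}(q)-\pi_{k+}(q)=(1-q^2)\,e_k(q).
\end{equation}
Moreover $\dim V_{k\pm}=\max_t\dim V_t$ for these $k$.
\end{prop}

\begin{proof}
Let $W_t=H^*_{S^1}(B,X_t)$, a finitely generated graded $\F_p[u]$-module. By Lemma \ref{lma: loc}, the rank of $W_{pt}$ is $\dim V_t$. By the Gysin sequence,
\[
\dim V_{pt}=\rank W_{pt}+2\cdot\#\{\text{cyclic torsion summands of }W_{pt}\}.
\]
So $\dim V_{pt}\geq\dim V_t$, with equality exactly when $W_{pt}$ is free.

By Lemma \ref{lma: support}, $\dim V_t$ attains its maximum on some interval $(k_0,k_0+1)$. Then for all non-integer $t\in(pk_0,pk_0+p)$ the dimension is again maximal and $W_t$ is free. Its Hilbert series is $\pi_t(q)/(1-q^2)$.

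A level $k$ in this interval is prime to $p$, so $H^*_{S^1}(X_{k+},X_{k-})$ is a torsion $\F_p[u]$-module. Its connecting map to the free module $W_{k+}$ must vanish. We obtain an exact sequence
\[
0\to W_{k+}\to W_{k-}\to H^*_{S^1}(X_{k+},X_{k-})\to0,
\]
and \eqref{eq: step} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm: covering}}

Put $\bar c_d=\sum_{k\in\Z}e_{k,d}$, which is $2N$-periodic by \eqref{eq: periodic}. Let $t_1=pk_0+\frac12$ and $t_2=pk_0+p-\frac12$. Summing \eqref{eq: step} gives
\[
\sum_{t_1<k<t_2}e_k(q)=\frac{\pi_{t_1}(q)-\pi_{t_2}(q)}{1-q^2}.
\]
Compare the coefficients of $q^d$ for $2t_1\delta+4\leq d\leq2t_2\delta-3$. By Lemma \ref{lma: local}(iv), the coefficient on the left is $\bar c_d$. By Lemma \ref{lma: support}, the coefficient on the right is the dimension of the part of $V_{t_1}$ in degrees of the same parity as $d$. Call it $D_0$ for even $d$ and $D_1$ for odd $d$.

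For $p$ large enough, this range of $d$ contains a full period. Hence
\begin{equation}\label{eq: covering}
\bar c_d=D_0\ \text{ for all even }d,\qquad \bar c_d=D_1\ \text{ for all odd }d .
\end{equation}
The Euler characteristic gives $D_0-D_1=1$. We also record that $\max_t\dim_{\F_p}V_t=D_0+D_1$.

By Lemma \ref{lma: local}(iv), the levels $k\leq0$ contribute only to degrees $d\leq2$, and only $k=0$ can contribute to $d=2$. Therefore $c_d=\bar c_d$ for $d\geq3$, which proves the theorem. Moreover,
\begin{equation}\label{eq: c2}
c_2=D_0-e_{0,2}.
\end{equation}
\qed

\medskip
Combining Theorem \ref{thm: covering} and \eqref{eq: c2} with \eqref{eq: Morse}, we obtain
\begin{equation}\label{eq: bars}
b_1=b_3+1-e_{0,2},\qquad b_3=b_5=b_7=\cdots .
\end{equation}

\subsection{Proof of Theorem \ref{thm: torsion}}

We use a standard algebraic fact twice. Suppose that a complex of free $\Z_{(p)}$-modules is filtered, and that the successive quotients have free homology, of finite total rank in each degree. Then it is filtered homotopy equivalent to a complex on the direct sum of these homology groups, whose differential $\partial$ strictly lowers the filtration. The number of cyclic summands in the torsion of $H_d$ is
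\begin{equation}\label{eq: tors}
\rank\partial_{d+1}-\rank(\partial_{d+1}\bmod p).
\end{equation}

Let $t\in(j,j+1)$, where $j\geq0$ is an integer, and fix a model $M\geq L(j+1)$. Let $R$ be the rank over $\Q$ of $\Delta\colon V_{t,2}\to V_{t,3}$. Choose a large prime $p$ for which $V_t$ has no $p$-torsion. We work with coefficients in $\Z_{(p)}$.

Filter the Borel construction of $Y_t$ by the skeleta of $BS^1$. This gives a complex on $\bigoplus_{i\geq0}V_t[2i]$ whose differential lowers $i$. The component lowering $i$ by one is $\pm p\Delta$, because the circle acts through its $p$-th power. Hence $\rank\partial_{d+1}\geq R$ for all large odd $d$. By Lemma \ref{lma: loc}, the differential vanishes modulo $p$. So, by \eqref{eq: tors}, the torsion of $H_d^{S^1}(Y_t)$ has at least $R$ cyclic summands for all large odd $d$.

Now pass to the model $pM$, and put $t_1=pj+\frac12$ and $t_2=pj+p-\frac12$. The fixed pair of $(B,X_{t_1})$ is equivariantly homeomorphic to $Y_t$. By Lemma \ref{lma: loc}, the torsion of $H_d^{S^1}(B,X_{t_1})$ also has at least $R$ summands for all large odd $d$. By the Gysin sequence and Lemma \ref{lma: support}, these groups are $2$-periodic for $d\geq2t_1\delta+4$. So the bound holds for all odd $d$ in this range.

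If $p$ is large enough, we can choose an odd $d$ with
\[
2t_1\delta+5\leq d\leq2t_2\delta-5 .
\]
By Lemma \ref{lma: support}, $H^{S^1}_*(B,X_{t_2})$ vanishes in degrees $d$ and $d+1$. Therefore
\[
H_d^{S^1}(X_{t_2},X_{t_1})\cong H_d^{S^1}(B,X_{t_1}).
\]
All levels between $t_1$ and $t_2$ are prime to $p$. So the left side is computed by a free complex with $e_{k,i}$ generators of degree $i$ at level $k$, and \eqref{eq: tors} gives $R\leq\rank\partial_{d+1}$.

Finally, all generators of degrees $d$ and $d+1$ lie at levels between $t_1$ and $t_2$. So $\rank\partial_{d+1}$ is the total number $b_d$ of finite bars of degree $d$. By \eqref{eq: bars}, this equals $b_3$. \qed

\section{The concatenation product}

In this section both pairs are elliptic and $x$ is non-degenerate. If $x^k$ is non-degenerate, then
\begin{equation}\label{eq: mu}
\mu(k)=2k\delta+2-2\big(\{k\theta_1\}+\{k\theta_2\}\big),
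\end{equation}
and this number is even. The circle $O_k$ is then Morse--Bott, with orientable negative bundle.

We take coefficients in $\F_p$, for a large prime $p$. The group $L_k$ is spanned by two classes. The class $\check x^k$, of degree $\mu(k)$, is represented by a single negative disc. The class $\hat x^k$, of degree $\mu(k)+1$, is represented by the negative disc bundle over $O_k$.

We say that such a class is \emph{completable} if it maps to zero in $V_{k-}$. Equivalently, its representative can be completed to a cycle by adding a chain in $\{a_k<0\}\cap\partial B$. By \eqref{eq: LES}, completability is determined by the Poincar\'e polynomials of $V_{k-}$ and $V_{k+}$. By Lemma \ref{lma: stab}, it does not depend on the model.

\subsection{The concatenation inequality}

Fix integers $k,l\geq1$ and an integer $c\geq L$. For $T\in\{k,l,k+l\}$, use the model $M=cT$, and reparametrize loops by $\R/T\Z$. Denote the spaces $Z_{cT}$ by $Z_{(T)}$.

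\begin{lma}\label{lma: concat}
There are a constant $\kappa>0$ and continuous, positively homogeneous maps
\[
\Phi\colon Z_{(k)}\oplus Z_{(l)}\to Z_{(k+l)},\qquad \sigma\colon Z_{(T)}\to\C^3,
\]
such that
\[
a_{k+l}\big(\Phi(\xi,\eta)\big)\leq a_k(\xi)+a_l(\eta)-\kappa\,|\sigma(\xi)-\sigma(\eta)|^2 .
\]
The map $\sigma$ is smooth near non-zero critical points, and $\Phi$ is smooth near pairs of such points. If $\xi$ is critical, then $\sigma(\xi)=z_\xi(0)$. If $\xi$ and $\eta$ are critical and $z_\xi(0)=z_\eta(0)$, then $\Phi(\xi,\eta)$ is the critical point corresponding to the concatenated orbit.
\end{lma}

\begin{proof}
We pass through the dual action functional, as in \cite{Vi}. Let $K=2\pi c-\varepsilon$, where $0<\varepsilon<2\pi/(k+l)$. The function $G=H+\frac K2|z|^2$ is strictly convex; let $G^*$ be its Legendre transform. On $T$-periodic loops, the operator $Q=-i\frac d{ds}+K$ is positive on $Z\oplus Z^+$ and negative on $Z^-$. For $w\in L^2(\R/T\Z,\C^3)$ put
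\[
\Psi_T(w)=\int_0^TG^*(w)\,ds-\tfrac12\ip{Q^{-1}w,w}.
\]
Since $\cA_T(z)=\frac12\ip{Qz,z}-\int G(z)$, Fenchel's inequality gives
\begin{equation}\label{eq: Fenchel}
\cA_T(z)\leq\Psi_T(w)+\tfrac12\ip{Q(z-Q^{-1}w),\,z-Q^{-1}w},
\end{equation}
with equality when $w=\nabla G(z)$.

Put $w_\xi=\nabla G(z_\xi)$. Then $z_\xi-Q^{-1}w_\xi$ lies in $Z$, where $Q$ is positive. So the equality case of \eqref{eq: Fenchel} gives
\begin{equation}\label{eq: up}
\Psi_T(w_\xi)\leq a_T(\xi).
\end{equation}
For arbitrary $w$, apply \eqref{eq: Fenchel} to $z\in Q^{-1}w+Z^-$. The min-max definition of $a_T$ gives
\begin{equation}\label{eq: down}
a_T(\Pi Q^{-1}w)\leq\Psi_T(w).
\end{equation}

Now let $w$ be the concatenation of functions $w_1$ on $[0,k]$ and $w_2$ on $[0,l]$. Put $y_j=Q^{-1}w_j$, $v=y_1(0)-y_2(0)$, $\omega_1=e^{i\varepsilon k}$ and $\omega_2=e^{i\varepsilon l}$. On the two intervals, $Q^{-1}w$ equals $y_j+e^{-iKs}v_j$. Continuity at the two junctions gives
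\[
v_1=-\frac{1-\omega_2}{1-\omega_1\omega_2}\,v,\qquad v_2=\frac{1-\omega_1}{1-\omega_1\omega_2}\,v .
\]
Moreover $\int e^{iKs}w_j\,ds=-i(\bar\omega_j-1)\,y_j(0)$. Therefore
\[
\ip{Q^{-1}w,w}-\ip{y_1,w_1}-\ip{y_2,w_2}=2\kappa|v|^2,\qquad
\kappa=\frac{\sin(\varepsilon k/2)\,\sin(\varepsilon l/2)}{\sin(\varepsilon(k+l)/2)}>0 .
\]
In other words,
\[
\Psi_{k+l}(w)=\Psi_k(w_1)+\Psi_l(w_2)-\kappa|v|^2 .
\]

Define $\sigma(\xi)=(Q^{-1}w_\xi)(0)$. Define $\Phi(\xi,\eta)=\Pi Q^{-1}w$, where $w$ is the concatenation of $w_\xi$ and $w_\eta$. The inequality now follows from \eqref{eq: up} and \eqref{eq: down}. The remaining claims hold because $z_\xi$ is smooth in $\xi$ near a non-zero critical point, and $Q^{-1}w_\xi=z_\xi$ at critical points.
\end{proof}

\begin{prop}\label{prop: join}
Suppose that $x^k$, $x^l$ and $x^{k+l}$ are non-degenerate and that $\mu(k+l)=\mu(k)+\mu(l)-2$. If $\hat x^k$ and $\check x^l$ are completable, then so is $\check x^{k+l}$.
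\end{prop}

\begin{proof}
Let $i_T=\mu(T)+6cT-4$ be the Morse index of $O_T$. Complete the negative disc bundle over $O_k$ to a cycle $\alpha$. Complete the negative disc at a point $\eta_0\in O_l$ to a cycle $\beta$. Their join consists of points $(s\xi,(1-s)\eta)$ with $0\leq s\leq1$. It is a cycle of dimension
\[
(i_k+1)+i_l+1=i_{k+l}.
\]

On the join, the right side of the inequality in Lemma \ref{lma: concat} is non-positive. It vanishes only where $\xi\in O_k$, $\eta=\eta_0$ and $s\,z_\xi(0)=(1-s)z_{\eta_0}(0)$. Since $x$ is simple, this is exactly one point, and $0<s<1$ there.

Near this point the join is a smooth disc. On it, the Hessian of $a_k+a_l$ is negative semidefinite. Its kernel is spanned by $\partial_s$ and the tangent to $O_k$. The derivative of $\sigma(s\xi)-\sigma((1-s)\eta)$ maps this kernel isomorphically onto the span of $x$ and $\dot x$. So the right side has a non-degenerate maximum at this point.

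Apply $\Phi$ and project radially to the unit sphere. We obtain a cycle which lies in $\{a_{k+l}<0\}$, except that it passes once through a point of $O_{k+l}$. Near that point it is a smooth disc of dimension $i_{k+l}$ on which $a_{k+l}$ has a non-degenerate maximum. Such a disc represents $\pm\check x^{k+l}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: product}}

Choose a large prime $p>m+l+1$. We first check that $\check x^l$ is completable. If $l=1$ and $\mu(1)\neq4$, this holds because $V_{1/2}$ lies in degree $4$. If $\mu(l)=0$, it holds because $V_{t,0}=0$ for all $t$. Indeed, by Lemma \ref{lma: local}, no $L_k$ with $k\geq1$ is non-zero in degree $-1$.

Suppose that $k$ satisfies the inequalities of the theorem. They depend only on $k$ modulo $m$. So we may assume that $k$ and $k+l$ both lie in the interval of Proposition \ref{prop: saturation}. The inequalities say that $x^k$ and $x^{k+l}$ are non-degenerate and that $\{(k+l)\theta_j\}=\{k\theta_j\}+\{l\theta_j\}$. By \eqref{eq: mu},
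\[
\mu(k+l)=\mu(k)+\mu(l)-2 .
\]

At a non-degenerate level $T$ in that interval, \eqref{eq: step} reads $\pi_{T+}-\pi_{T-}=q^{\mu(T)+2}-q^{\mu(T)}$. By \eqref{eq: LES}, the class $\hat x^T$ is completable and $\check x^T$ is not. Taking $T=k$ and $T=k+l$ contradicts Proposition \ref{prop: join}. \qed

\section{Proof of the main theorem}

\subsection{Degenerate maxima}

A simple isolated closed orbit in $\R^6$ is a \emph{symplectically degenerate maximum} if all its multipliers equal $1$ and its equivariant local homology is non-zero in the degree equal to its mean index plus $2$. A star-shaped hypersurface carrying such an orbit has infinitely many closed characteristics \cite[Theorem 4.1]{GG}; see also \cite{GHHM,LL}.

\begin{lma}\label{lma: SDM}
We have $e_{0,2}=0$, and hence $b_1=b_3+1$.
\end{lma}

\begin{proof}
Suppose that $e_{0,2}\neq0$, that is, $e_{m,2N+2}\neq0$. By \eqref{eq: Bott}, both pairs are elliptic, $s_\lambda^+=g_\lambda$ for each $\lambda$, and $f_m^0$ has a strict local maximum. Every $f^0_k$ is a restriction of $f_m^0$, up to a positive factor. So $C(k)$ has rank one and lies in the even degree $\mu_0(k)+g(k)$.

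Thus $D_1=0$ and $D_0=1$, and $\dim_{\F_p}V_t=1$ for all $t$ and all sufficiently large $p$. Since $L_1$ has rank two, \eqref{eq: LES} forces $L_1\to V_{1/2}$ to be non-zero. So $e_{1,4}\neq0$, and $\delta\geq1$ by Lemma \ref{lma: local}(iv).

On the other hand, by \eqref{eq: covering}, any $m$ consecutive levels carry $N$ generators in total. Each level carries at most one, so $\delta=N/m\leq1$. Hence $\delta=1$. By Lemma \ref{lma: local}(iv) again, $g(1)=2$. So $x$ is a symplectically degenerate maximum, which is impossible. The last claim follows from \eqref{eq: bars}.
\end{proof}

\subsection{Bars of degree one}

Fix a sufficiently large model. Since $h_1=0$, all bars of degree one are finite, and there is at least one by Lemma \ref{lma: SDM}. Let $\ell$ be the highest level at which one of them is born. By Lemma \ref{lma: local}(iv), a generator of degree $1$ at level $k$ has $k\delta\leq1$, and a generator of degree $3$ has $k\delta\geq1$.

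\begin{lma}\label{lma: overlap}
Some bar of degree one is born below level $\ell$. If $\ell\delta<1$, then some bar of degree one dies at a level at most $\ell$.
\end{lma}

\begin{proof}
Put $t=\ell+\frac12$. If either assertion fails, all bars of degree one contain $t$, so $\dim E_{t,1}=b_1$.

We claim that $u\colon E_{t,3}\to E_{t,1}$ is then zero. If all these bars are born at $\ell$, then $E_{t,1}$ injects into $H^{S^1}_1(X_{\ell+},X_{\ell-};\Q)$, and $u$ acts by zero on the local homology. If $\ell\delta<1$, then $E_{t,3}=0$. This proves the claim.

Also $E_{t,-1}=0$. So in the Gysin sequence of $(X_t,X_{1/2})$, the map $H_1\to E_{t,1}$ is onto and the map $E_{t,1}\to H_2$ is injective. Hence $\Delta\colon H_1\to H_2$ has rank $b_1$.

Since $V_{1/2}$ lies in degree $4$, the connecting maps identify this operator, up to sign, with $\Delta\colon V_{t,2}\to V_{t,3}$. Theorem \ref{thm: torsion} gives $b_1\leq b_3$, contradicting Lemma \ref{lma: SDM}.
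\end{proof}

In particular, generators of degree one occur at two different levels, both at most $1/\delta$. Consequently $\delta\leq\frac12$.

\subsection{Reduction to an elliptic orbit of index zero}

Call a pair \emph{rotating} if it is elliptic and different from $1$.

\begin{prop}\label{prop: elliptic}
Both pairs are rotating, and $\mu(1)=0$.
\end{prop}

\begin{proof}
Suppose first that no pair is rotating. Then $2\delta$ is an integer, so $2\delta=1$, and one pair is negative hyperbolic. By Lemma \ref{lma: local}, level $k$ has generators only in degree $k+\epsilon$, for a fixed $\epsilon$. So degree one occurs at only one level, a contradiction.

Suppose next that exactly one pair is rotating, say the first. There are two cases.

\emph{The second pair is negative hyperbolic.} If $k\theta_1\notin\Z$, then by Lemma \ref{lma: local}(i) a generator at level $k$ has the parity of $\mu(1)$, which is even. If $k\theta_1\in\Z$, the generators have degree $2k\delta+\epsilon$, for a fixed $\epsilon$. Again degree one occurs at only one level.

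\emph{The second pair is positive hyperbolic or equal to $1$.} Then $\theta_2\in\Z$. For $m\nmid k$, the germ $f^0_k$ is that of level one, and $\Z/k$ acts trivially on $C(k)$. Thus
\[
e_k=b\,q^{2\lfloor k\delta\rfloor+1+\epsilon}\qquad(m\nmid k),
\]
with $b\geq0$ and $\epsilon\in\{-1,0,1\}$ independent of $k$. If $b=0$ or $\epsilon\neq0$, odd generators occur only at multiples of $m$. At most one of these is at most $1/\delta=m/N$, a contradiction. So $b>0$ and $\epsilon=0$.

Even generators now occur only at multiples of $m$. By Lemma \ref{lma: local}, those at level $m$ all have the same degree. Since $D_0\geq1$, \eqref{eq: covering} forces $N=1$, and this degree is $0$, $2$ or $4$. Lemma \ref{lma: SDM} excludes $4$. Degree $0$ would give $D_0=1$ by Lemma \ref{lma: local}(iii), hence $D_1=0$, contrary to $b>0$.

So generators of degree $2$ occur only at level $m$, and all bars of degree one die there. Then $\ell<m=1/\delta$, and none of these bars dies at a level at most $\ell$. This contradicts Lemma \ref{lma: overlap}.

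Hence both pairs are rotating. Since $0<\delta\leq\frac12$, the sum $\{\theta_1\}+\{\theta_2\}$ equals $\delta$ or $1+\delta$. In the first case $\mu(1)=2$ and $\{\theta_j\}<\frac12$ for both $j$, which contradicts Theorem \ref{thm: product} with $k=l=1$. In the second case $\mu(1)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}

Let $m_j\geq2$ be the order of $\theta_j$ in $\R/\Z$, labelled so that $m_1\leq m_2$. By Proposition \ref{prop: elliptic}, it remains to show that $\theta_1+2\theta_2\in\Z$ if $m_1\geq4$. So assume that $m_1\geq4$.

Let $\Lambda\subset(\R/\Z)^2$ be the cyclic group of order $m$ generated by $(\theta_1,\theta_2)$. We represent its points in $[0,1)^2$, and put $v_l=-l(\theta_1,\theta_2)$. By \eqref{eq: mu}, if $v_l=(X,Y)$ with $X,Y>0$ and $X+Y+l\delta=1$, then $\mu(l)=0$. Theorem \ref{thm: product} therefore gives:
\begin{enumerate}[label=($*$)]
\item for such a point $v_l$, the group $\Lambda$ has no point in $(0,X)\times(0,Y)$.
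\end{enumerate}

Put $h=m/m_1$. The points of $\Lambda$ with first coordinate $i/m_1$ form \emph{column $i$}, which consists of $h$ points spaced by $1/h$. Column $0$ is generated by $(0,m_1\delta)=(0,N/h)$, so $N$ and $h$ are coprime.

Odd generators occur only at multiples of $m_1$ or $m_2$. By Lemma \ref{lma: overlap}, two such multiples are at most $1/\delta$. In particular $m_1\delta<1$, that is, $N<h$.

Let $Y_1\in(0,1/h]$ be the least positive height in column $1$. If $Y_1=1/h$, then $\Lambda$ is generated by $(1/m_1,0)$ and $(0,1/h)$, and so $m_2=h$. Choose $j$ with $1\leq j<m_1$ such that $v_j$ lies in column $2$. Then $(*)$ gives $1-2/m_1-j\delta\leq Y_1$. Multiplying by $h$, and using $j\leq m_1-1$, we obtain
\begin{equation}\label{eq: column}
h-N-\frac{2h-N}{m_1}\;\leq\;h-\frac{2h+jN}{m_1}\;\leq\;hY_1\;\leq\;1 .
\end{equation}
We distinguish three cases.

\medskip
\emph{Case 1: $2N<h$.} Here $h\geq3$. If $m_1=4$, then $j=2$, and the second term of \eqref{eq: column} is
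\[
\frac{h-N}2\geq\frac{h+1}4 .
\]
If $m_1\geq5$, the first term is at least
\[
\frac{3h-4N}5\geq\frac{h+2}5 .
\]
In either case \eqref{eq: column} forces $h=3$ and $Y_1=1/h$. Then $m_2=3<m_1$, a contradiction.

\medskip
\emph{Case 2: $2N>h$.} Now $1/\delta<2m_1$. So the bars of degree one are born exactly at the levels $m_1$ and $m_2$, where $m_1<m_2\leq1/\delta<2m_1$. Put $h'=m/m_2$. Then $2\leq h'<h$ and $N\leq h'$. As above, $N$ and $h'$ are coprime, so $N<h'$ and $m_2\delta<1$.

By Lemma \ref{lma: overlap}, there is a generator of degree $2$ at a level in $(m_1,m_2]$. By Lemma \ref{lma: local}(ii), it is not at level $m_2$. Hence $m_2\geq m_1+2$.

Let $\gamma=\gcd(m_1,m_2)$, so that $m_1=\gamma h'$ and $m_2=\gamma h$. Put $e=h-N-1\geq1$. From $N+2\leq h\leq2N-1$ we get $N\geq3$. Since $m_1\geq\gamma(N+1)$, inequality \eqref{eq: column} yields
\[
\gamma(N+1)e\leq N+2+2e .
\]
For $\gamma\geq2$ this gives $N\leq2$, which is impossible.

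For $\gamma=1$ we have $h\geq h'+2\geq N+3$. So $e\geq2$, and $N\geq4$ because $h\leq2N-1$. The inequality becomes $(N-1)e\leq N+2$, which leaves only $N=4$, $m_1=5$ and $m_2=7$. Then $\Lambda=\Z/5\times\Z/7$. The coordinates of $v_1$ add up to $1-\delta=\frac{31}{35}$, so $v_1=(\frac35,\frac27)$. The point $(\frac15,\frac17)$ contradicts $(*)$.

\medskip
\emph{Case 3: $2N=h$.} Then $N=1$, $h=2$ and $m=2m_1$. Multiply all coordinates by $m$, so that they become integers modulo $m$. The coordinates of $v_l$ add up to $-l$ modulo $m$. So $(*)$ applies to every point of $\Lambda$ with positive coordinates whose sum is less than $m$. Moreover, no non-zero point has coordinate sum $m$.

The lowest point of positive height in column $1$ is $(2,y)$, where $y=mY_1$. We have $1\leq y\leq m_1-1$, because $m_2\neq h$. The point $(4,2y)$ also lies in $\Lambda$, so the previous paragraph gives $4+2y>m$. Hence $y=m_1-1$.

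The other point of column $1$ is $(2,y+m_1)\equiv(2,-1)$. It has order $m$, so it generates $\Lambda$. Every point $(X,Y)\in\Lambda$ therefore satisfies $X+2Y\equiv0$. In particular $\theta_1+2\theta_2\in\Z$, that is, $\lambda_1\lambda_2^2=1$. \qed

\end{document}
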